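# Centres of extremal paths and the conjectures of Valette and Lusztig

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a group acting properly and cocompactly on a proper CAT(0) space of finite asymptotic Assouad–Nagata dimension has the rapid decay property. This proves Valette's conjecture, and hence the Baum–Connes conjecture, for cocompact lattices in semisimple groups of arbitrary rank. The proof is the metric version of an argument with walls and sectors, which proves Lusztig's boundedness conjecture with the conjectured sharp constant.

## 1. Results

### Rapid decay

A finitely generated group Γ has *property RD* if there are constants C, d such that
$$\|f\|_{\rm op}\le C(1+r)^d\|f\|_2$$
for every function f supported in the ball of radius r. Here ‖f‖_op is the norm of convolution by f on ℓ²Γ. Valette conjectured that cocompact lattices in real and p-adic semisimple groups have RD ([Va]; [Ch, Conjecture 1]).

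The conjecture was known in the following cases (see the survey [Ch]):

- rank one, by Haagerup, Jolissaint and de la Harpe;
- buildings of type Ã₂ and Ã₁×Ã₁, by Ramagge, Robertson and Steger [RRS], with a recent new proof for Ã₂ by Boyer and Nguyen [BN];
- SL₃(ℝ) and SL₃(ℂ), by Lafforgue [La1];
- SL₃(ℍ), E₆₍₋₂₆₎, and products of the preceding groups, by Chatterji.

Valette and Perrone proved the inequality for radial functions. To my knowledge, the conjecture was open already for SL₄(ℝ) and Sp₄(ℚₚ).

A metric space has *finite asymptotic Assouad–Nagata dimension* if there are M and C₀ with the following property. For all sufficiently large s, the space has a cover by sets of diameter at most C₀s such that every set of diameter at most s meets at most M members.

**Theorem A.** *Let Γ act properly and cocompactly by isometries on a proper CAT(0) space of finite asymptotic Assouad–Nagata dimension. Then Γ has property RD.*

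**Corollary B.** *The following groups have property RD and satisfy the Baum–Connes conjecture without coefficients:*

1. *cocompact lattices in finite products of connected semisimple Lie groups with finite centre and semisimple algebraic groups over non-archimedean local fields;*
2. *groups acting properly and cocompactly on the Davis realization of a locally finite building of any Coxeter type of finite rank.*

The exponent d that we obtain is very large. We do not treat CAT(0) groups without the dimension hypothesis.

### Hecke algebras

Let (W,S) be a Coxeter system of finite rank. Let L: S → ℤ_{>0} take equal values on conjugate generators, and extend L additively along reduced words. The Hecke algebra has basis (T_w) over ℤ[v,v⁻¹], with
$$T_xT_s=\begin{cases}T_{xs}&\text{if } xs>x,\\ T_{xs}+(v^{L(s)}-v^{-L(s)})\,T_x&\text{if } xs<x.\end{cases}\tag{1}$$
Write T_xT_y = Σ f_{x,y,z}T_z. When the parabolic subgroup W_I is finite, w_I denotes its longest element.

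**Theorem C.** *For all x, y, z ∈ W,*
$$\deg_v f_{x,y,z}\le \max\{L(w_I): I\subseteq S,\ W_I\text{ finite}\}.$$

This is Lusztig's Conjecture 13.4 in [Lu], posed earlier by Xi for equal parameters. It is sharp, since f_{w_I,w_I,w_I} has degree L(w_I).

It was known for finite and affine groups (Lusztig), rank three (Zhou, Gao), complete Coxeter graphs (Xi, Shi–Yang), and graphs with no label 3 (Li–Shi, after Belolipetsky). The best general result is due to Chen and Hu [CH], who also give these references. They prove that a bound exists, but their bound can exceed the conjectured one.

### Method

Our starting point is the wall argument of Kristof-Tessier [KT, §§4–5]. He reflects one wall in another, uses the angle to compare the wall with its reflection, and passes to the walls bounding a canonical sector. A bound on the number of pairwise intersecting walls then gives a uniform estimate.

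In §2 we apply the reflection and sector argument to the walls on which an extremal gallery is folded. They turn out to cut out a sector, whose apex serves as a centre for the gallery. After traversing the gallery many times, we can move the base point to its beginning at a cost that depends only on this centre. On the other hand, starting from the base point saves one full factor of the norm being estimated. Comparing the two gives the bound.

In §3 we carry out the same plan in a CAT(0) space. A Markov chain replaces the extremal gallery, circumcentres replace the apex, and covers of bounded multiplicity take over the role of walls. The two sections are logically independent.

Folded galleries are a standard tool going back to Deodhar. Step 1 of §3 is operator norm localization [CTWY]. Step 3 is inspired by the centroid arguments of [RRS], [La1] and [Sa].

## 2. Proof of Theorem C

### Notation

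Let V be the geometric representation of W, with invariant form B normalized so that B(α,α)=1 for roots α. A root α has a reflection s_α and a wall H_α ⊂ V*.

Fix a point e in the open fundamental chamber. We identify w ∈ W both with a chamber and with the point we. Thus β(w) ≠ 0 for every root β, and β is a positive root exactly when β(1) > 0.

The Tits cone, which is the union of the closed chambers, is convex. A point p of the closed fundamental chamber has stabilizer W_I, where I = {s : α_s(p)=0} [Da, Appendix D]. Since adjacent chambers are separated by only one wall, we also have:

(∗) If the chamber u is adjacent to H_α and β ≠ ±α is a root, then β has the same sign at u, at s_αu, and at their midpoint, which lies on H_α.

A *gallery* of type (s₁,…,s_l) is a sequence π = (x₀,…,x_l) in which each step is either a *crossing*, x_j = x_{j−1}s_j, or a *fold*, x_j = x_{j−1}. The wall of step j is the wall between x_{j−1} and x_{j−1}s_j. The *weight* of π is the sum of L(s_j) over its folds. Put
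$$Q(\pi)=\{a\in W:\ \text{for every fold } j,\text{ the wall of step } j\text{ separates } a \text{ from } x_j\}.$$
This is an intersection of half-spaces, so it contains every minimal gallery between two of its chambers.

Let ⟨ , ⟩ be the bilinear form for which the T_w are orthonormal. By (1) and its left-handed version, left and right multiplication by T_s are self-adjoint. Leading terms never cancel when (1) is iterated. Hence, for any word,
$$\deg\langle T_xT_{s_1}\cdots T_{s_l},T_z\rangle=\max\{\text{weight}(\pi):\ \pi \text{ of this type from } x \text{ to } z,\ 1\in Q(\pi)\}.\tag{2}$$

Fix y ∈ W and a reduced word for it. Let A = max_{x,z} deg f_{x,y,z}, which is at most L(y). We may assume A > 0.

Choose a gallery π of this type, of weight A, with 1 ∈ Q := Q(π). Let x be its first chamber. By (2) and translation, no gallery π′ of this type with Q(π′) ≠ ∅ has larger weight.

### The fold walls cut out a sector

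**Lemma 2.1.** *The gallery π crosses no wall adjacent to a chamber of Q. In particular, a root that takes both signs on Q has constant sign on π.*

*Proof.* Let H be a wall adjacent to a ∈ Q, with reflection t. Apply t to every chamber of π that lies on the same side of H as a. This gives a gallery π′ of the same type, in which each crossing of H has become a fold on the side away from a.

Consider an old fold at a chamber m that has been reflected. Its wall H′ separates m from a, so H′ ≠ H. The wall tH′ separates tm from ta. It also separates tm from a, because only H separates a from ta.

Thus a ∈ Q(π′). If π crossed H, then π′ would have weight greater than A, which is impossible. The last assertion follows because Q is gallery-connected. ∎

Let Δ be the set of roots α for which some a_α ∈ Q is adjacent to H_α and satisfies α(a_α) > 0 and s_αa_α ∉ Q. Each such H_α is the wall of a fold, say at the chamber m_α of π. So α is positive on Q. It is negative at m_α, and hence on all of π by Lemma 2.1.

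A minimal gallery that leaves Q does so through one of these walls. Therefore
$$Q=\{a:\alpha(a)>0\text{ for all }\alpha\in\Delta\}.$$
The set Δ is nonempty because π has a fold.

**Lemma 2.2.** *The group W′ = ⟨s_α : α ∈ Δ⟩ is a finite reflection group with simple system Δ.*

*Proof.* Let α, α′ ∈ Δ be distinct. Suppose that γ = cα − c′α′ is a root, with c, c′ > 0. Evaluating γ at the midpoints in (∗) gives
$$\gamma(a_\alpha)<0<\gamma(a_{\alpha'}),\qquad \gamma(m_{\alpha'})<0<\gamma(m_\alpha).$$
This contradicts Lemma 2.1, so no root has coefficients of opposite signs in α and α′.

Applying this to s_αα′ gives B(α,α′) ≤ 0. If B(α,α′) > −1, the two roots span a Euclidean plane. No mirror of the dihedral group they generate meets the open sector {α>0, α′>0} in that plane, so the sector has angle π/m for an integer m ≥ 2. Hence
$$B(\alpha,\alpha')\in(-\infty,-1]\cup\{-\cos(\pi/m):m\ge2\}.$$

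By Dyer's criterion [Dy, Theorem 4.4], a set of positive roots with such pairwise products is the canonical simple system of the reflection subgroup it generates.

In particular, each positive root of W′ is a nonnegative combination of Δ, so its wall separates 1 from x. There are only finitely many such walls, so W′ is finite. ∎

Define the centre
$$p=\frac1{|W'|}\sum_{u\in W'}ux .$$
It is fixed by W′, and by convexity it lies in the interior of the Tits cone.

**Lemma 2.3.** *If a root β is negative somewhere on Q and negative somewhere on π, then β(p) < 0.*

*Proof.* First suppose that β is negative on all of Q. Let m be a chamber of π with β(m) < 0. For small ε > 0, the point p − εm lies in the Tits cone, and every α ∈ Δ is positive there. So this point lies in the closure of a chamber of Q. It follows that β(p) ≤ εβ(m) < 0.

Any counterexample therefore takes both signs on Q. By Lemma 2.1 it is negative on all of π.

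Suppose β is a counterexample, and fix b ∈ Q with β(b) < 0. Replace β by the counterexample in the finite orbit W′β with the smallest value at b.

Suppose B(α,β) > 0 for some α ∈ Δ. Then the reflected root satisfies
$$(s_\alpha\beta)(b)<\beta(b)<0,\qquad (s_\alpha\beta)(m_\alpha)<0,\qquad (s_\alpha\beta)(p)=\beta(p).$$
The middle inequality is (∗), which applies because β takes both signs on Q and so differs from ±α. This contradicts minimality. Hence B(α,β) ≤ 0 for all α ∈ Δ.

It follows that uβ − β is a nonnegative combination of Δ for every u ∈ W′. Indeed, if us_α is longer than u in W′, then uα is a positive root of W′ and us_αβ = uβ − 2B(α,β)uα, so we may induct on length.

All of Δ is negative at x, so β(u⁻¹x) ≤ β(x) < 0 for every u ∈ W′. Averaging gives β(p) < 0, a contradiction. ∎

Take a chamber u whose closure contains p, and let a be a shortest element of W′u. Then α(a) > 0 for all α ∈ Δ, so a ∈ Q. The closure of a also contains p. Translate the whole configuration so that a = 1. The stabilizer of p is now a standard parabolic subgroup W_I containing W′.

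We claim that Δ = {α_s : s ∈ I}. If s ∈ I and α_s ∉ Δ, then s ∈ Q. Both α_s and −α_s are then negative somewhere on Q. One of them is negative at x, and it vanishes at p, contradicting Lemma 2.3. Hence α_s ∈ Δ for all s ∈ I. So W′ = W_I, and its simple system Δ is as claimed.

In particular W_I is finite, and x′ := w_Ix lies in Q. Positive roots are nonnegative at p, so by Lemma 2.3 none of them is negative at both x and x′. Thus no wall separates 1 from both x and x′. Lengths therefore add in the product x′⁻¹x, and
$$T_{x'^{-1}}T_x=T_{x'^{-1}x}.\tag{3}$$

### Repeating the gallery

Let n = ℓ(w_I) ≥ 1 and h = (T_yT_{y⁻¹})ⁿ. Traverse π forwards and then backwards, n times. This gives a closed gallery (z_j) based at x, of weight 2nA. Each round trip has a fold on every wall H_{α_s} with s ∈ I.

We define a new gallery (u_jz_j) of the same type, with u_j ∈ W_I. Start with u₀ = w_I. If step j is a fold on H_{α_s}, where s ∈ I and u_{j−1}s < u_{j−1}, put u_j = u_{j−1}s. This turns that fold into a crossing. At all other steps put u_j = u_{j−1}.

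Until it reaches 1, the element u_j gets shorter during every round trip. So the new gallery runs from x′ to x. The removed folds spell a reduced word for w_I, and L is constant on conjugate generators. The new weight is therefore 2nA − L(w_I).

We check that the wall of each remaining fold separates its chamber from 1. Let β be the positive root of the original fold, so β(z_j) < 0. We need u_jβ to be positive.

- If β is not a root of W_I, this holds because W_I permutes the positive roots outside its own root system.
- If β = α_s with s ∈ I, it holds because u_js > u_j.
- No other root of W_I can occur. By (∗), all of Δ would be negative at s_βz_j, whereas β is positive there.

Now (2), self-adjointness and (3) give
$$2nA-L(w_I)\le\deg\langle T_{x'}h,T_x\rangle=\deg\langle h,T_{x'^{-1}x}\rangle .$$

Self-adjointness also gives f_{u,y⁻¹,z} = f_{z,y,u}. So right multiplication by T_y or T_{y⁻¹} raises the largest degree of a coefficient by at most A. The first factor T_y of h has degree 0, so every coefficient of h has degree at most (2n−1)A.

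Hence 2nA − L(w_I) ≤ (2n−1)A, that is, A ≤ L(w_I). ∎

## 3. Proof of Theorem A

Let X be the CAT(0) space, fix o ∈ X, and put Γ_r = {g : d(o,go) ≤ r}. This set is finite.

For finitely supported f, let P_f be the operator on ℓ²Γ with matrix P_f(x,y) = f(x⁻¹y). The left and right regular representations are equivalent, so ‖P_f‖ = ‖f‖_op. Define
$$R(r)=\sup\{\|P_f\|/\|f\|_2:\ f\ge0,\ f\neq0,\ \operatorname{supp}f\subseteq\Gamma_r\}\le|\Gamma_r|^{1/2}.$$
We will find constants C₁ and r₀ such that
$$R(r)\le C_1R(r/2)\qquad\text{for all } r\ge r_0.\tag{4}$$
Iterating (4) bounds R by a polynomial. This gives RD, because ‖P_f‖ ≤ ‖P_{|f|}‖ and the orbit map is a quasi-isometry.

### Two lemmas

The first lemma rounds points of X to group elements, in such a way that nearby points have overlapping roundings.

**Lemma 3.1.** *There are D ≥ 1, κ ∈ (0,1] and s₀ such that, for every s ≥ s₀, there are nonnegative unit vectors a_z ∈ ℓ²Γ, indexed by z ∈ X, satisfying:*

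1. *if a_z(p) ≠ 0, then d(po,z) ≤ Ds;*
2. *if d(z,z′) ≤ s, then ⟨a_z,a_{z′}⟩ ≥ κ.*

*Proof.* For large s, take a cover by nonempty sets of diameter at most 2C₀s such that each closed ball of radius s meets at most M members. By cocompactness, for each member Z we can choose p_Z ∈ Γ with d(p_Zo,Z) ≤ s.

Let E_z be the set of those p_Z for which Z meets the closed s-ball about z. Then 1 ≤ |E_z| ≤ M. Let a_z be the indicator function of E_z, normalized in ℓ².

Property 1 holds with D = 2C₀+2. If d(z,z′) ≤ s, any member containing z contributes to both E_z and E_{z′}. So property 2 holds with κ = 1/M. ∎

A finite nonempty set F ⊂ X has a circumradius ρ(F) and a unique circumcentre c(F) [BH, II.2.7]. Uniqueness gives c(gF) = gc(F).

**Lemma 3.2.** *If F ⊆ F′, then d(c(F),c(F′))² ≤ ρ(F′)² − ρ(F)².*

*Proof.* Let δ be this distance. Let z_t be the point at fraction t along the geodesic from c(F) to c(F′). The CAT(0) inequality gives
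$$\rho(F)^2\le\max_{u\in F}d(z_t,u)^2\le(1-t)\rho(F)^2+t\rho(F')^2-t(1-t)\delta^2 .$$
Subtract ρ(F)², divide by t, and let t → 0. ∎

We now prove (4). Put
$$r_0=4Ds_0,\qquad J=\lceil 256D^4\rceil .$$
Let r ≥ r₀ and s = r/(4D). Let f ≥ 0 be nonzero and supported in Γ_r. Assume for now that f(g) = f(g⁻¹) for all g. Write P = P_f and A = ‖P‖.

For a path ω = (x₀,…,x_k) in Γ, meaning any sequence of group elements, put
$$w(\omega)=\prod_{i=1}^kP(x_{i-1},x_i),\qquad c(\omega)=c(\{x_0o,\dots,x_ko\}),$$
and define ρ(ω) similarly. All three are unchanged when ω is reversed. Moreover, w(gω) = w(ω) and c(gω) = gc(ω).

### Step 1. A nearly extremal Markov chain in a ball

The matrix P is symmetric and nonnegative. So there is a finitely supported unit vector ξ ≥ 0 with ⟨Pξ,ξ⟩ ≥ A/2.

Apply Lemma 3.1 at scale r, and put ξ_p(x) = ξ(x)a_{xo}(p). Then Σ_p‖ξ_p‖² = 1. Since P(x,y) vanishes unless d(xo,yo) ≤ r,
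$$\sum_p\langle P\xi_p,\xi_p\rangle=\sum_{x,y}P(x,y)\xi(x)\xi(y)\langle a_{xo},a_{yo}\rangle\ge\kappa A/2 .$$
Hence, for some p, the restriction of P to the finite set U = {x : d(xo,po) ≤ Dr} has largest eigenvalue
$$\lambda\ge\kappa A/2.\tag{5}$$
Choose a nonnegative unit eigenvector φ for λ, and shrink U to the support of φ.

Let (Y_i), i ∈ ℤ, be the stationary Markov chain on U with stationary law φ² and transition probabilities P(x,y)φ(y)/(λφ(x)). For every path ω = (x₀,…,x_k) in U,
$$\Pr[(Y_0,\dots,Y_k)=\omega]=\lambda^{-k}\varphi(x_0)\,w(\omega)\,\varphi(x_k).\tag{6}$$
This law is invariant under reversal.

### Step 2. Each endpoint predicts the centre

Put v_k = 𝔼 ρ(Y₀,…,Y_k)². Since Uo lies in a ball of radius Dr, we have 0 ≤ v_k ≤ D²r². By telescoping, some k ∈ {1,2,4,…,2^{J−1}} satisfies
$$v_{2k}-v_k\le D^2r^2/J .$$
Fix this k. It is bounded independently of r and f.

Let c⁻, c⁺ and c⁰ be the circumcentres of the chain over the time intervals [−k,0], [0,k] and [−k,k]. Lemma 3.2 and stationarity give 𝔼 d(c^±,c⁰)² ≤ v_{2k} − v_k. Therefore
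$$\mathbb E\,d(c^+,c^-)^2\le 4D^2r^2/J\le s^2/4 .$$
By Markov's inequality, Pr[d(c⁺,c⁻) > s] ≤ 1/4.

Given Y₀ = x, the points c⁺ and c⁻ are independent. So for each x ∈ U, some possible value m(x) ∈ X of c⁻ satisfies
$$\Pr[d(c^+,m(x))>s\mid Y_0=x]\le\Pr[d(c^+,c^-)>s\mid Y_0=x].$$
Averaging over x gives Pr[d(c⁺,m(Y₀)) > s] ≤ 1/4. By reversal, Pr[d(c⁺,m(Y_k)) > s] ≤ 1/4 as well.

Call a path ω = (x₀,…,x_k) in U *good* if both m(x₀) and m(x_k) lie within distance s of c(ω). Good paths have total probability at least 1/2. By (6),
$$\sum_{\omega\text{ good}}\varphi(x_0)\,w(\omega)\,\varphi(x_k)\ge\lambda^k/2.\tag{7}$$

### Step 3. A function supported in the ball of half the radius

From now on, a_z denotes the vectors of Lemma 3.1 at scale s. They need not depend equivariantly on z, so we attach a translated copy of the family to each x ∈ Γ:
$$a^x_z(p)=a_{x^{-1}z}(x^{-1}p).$$
For each fixed x, these are nonnegative unit vectors with properties 1 and 2. They also satisfy a^{gx}_{gz}(gp) = a^x_z(p).

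We round the centre of a path twice, once from each endpoint. For x, p, y, q ∈ Γ, define
$$K(x,p;y,q)=\sum_{\omega:\,x\to y}w(\omega)\,a^x_{c(\omega)}(p)\,a^y_{c(\omega)}(q).$$
The sum runs over all k-step paths from x to y in Γ, including those that leave U. It has finitely many nonzero terms.

The kernel K is invariant under simultaneous left translation of its four arguments. By property 1, it vanishes unless d(po,qo) ≤ 2Ds = r/2. For fixed x and y, the triangle inequality in ℓ²(Γ×Γ) gives
$$\Big(\sum_{p,q}K(x,p;y,q)^2\Big)^{1/2}\le\sum_{\omega:\,x\to y}w(\omega)=P^k(x,y).\tag{8}$$

By invariance, the formula
$$h(p^{-1}q)=\Big(\sum_{x,y}K(x,p;y,q)^2\Big)^{1/2}$$
defines a function h ≥ 0 supported in Γ_{r/2}. Translating each term by x⁻¹ and using (8), we get
$$\|h\|_2^2=\sum_{x,y,q}K(x,1;y,q)^2=\sum_{p,y,q}K(1,p;y,q)^2\le\sum_yP^k(1,y)^2=\|P^k\delta_1\|^2 .$$
As in §2, the first step from the base point is cheap: ‖Pδ₁‖ = ‖f‖₂. Hence
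$$\|h\|_2\le A^{k-1}\|f\|_2.\tag{9}$$

### Step 4. This function has large operator norm

Put ψ(x,p) = φ(x)a^x_{m(x)}(p) for x ∈ U, and ψ(x,p) = 0 otherwise. Put η(p) = (Σ_x ψ(x,p)²)^{1/2}. Both ψ and η are unit vectors.

For each p and q, apply Cauchy–Schwarz in the pair (x,y). This gives
$$\langle P_h\eta,\eta\rangle=\sum_{p,q}\eta(p)\,h(p^{-1}q)\,\eta(q)\ \ge\sum_{x,p,y,q}\psi(x,p)\,K(x,p;y,q)\,\psi(y,q).$$
By the definition of K, the right side equals
$$\sum_{\omega}\varphi(x_0)\,w(\omega)\,\varphi(x_k)\,\big\langle a^{x_0}_{m(x_0)},a^{x_0}_{c(\omega)}\big\rangle\,\big\langle a^{x_k}_{m(x_k)},a^{x_k}_{c(\omega)}\big\rangle,$$
summed over all k-step paths with both endpoints in U.

Every term is nonnegative. For a good path, both inner products are at least κ. So (7) and (5) give
$$\|P_h\|\ge\tfrac12\kappa^2\lambda^k\ge\tfrac12\kappa^2(\kappa/2)^kA^k.\tag{10}$$

### Conclusion

By the definition of R, we have ‖P_h‖ ≤ R(r/2)‖h‖₂. Insert (9) and (10) and cancel A^{k−1}. Since k ≤ 2^J,
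$$\|P_f\|=A\le 2\kappa^{-2}(2/\kappa)^{2^J}R(r/2)\,\|f\|_2 .$$

For a general f ≥ 0 supported in Γ_r, apply this to g ↦ f(g)+f(g⁻¹). That function is symmetric, is supported in Γ_r, dominates f, and has ℓ²-norm at most 2‖f‖₂. This proves (4) with C₁ = 4κ⁻²(2/κ)^{2^J}, and hence Theorem A. ∎

## 4. Proof of Corollary B

A group as in part 1 acts properly and cocompactly on a finite product of symmetric spaces of noncompact type and locally finite Bruhat–Tits buildings. This product is a proper CAT(0) space. Lang and Schlichenmaier [LS, §§2–3] prove that homogeneous Hadamard manifolds and Euclidean buildings have finite Assouad–Nagata dimension, and that finiteness passes to finite products. So Theorem A applies.

For part 2, the Davis realization of a building is CAT(0) [Da, Chapter 18], and it is proper when the building is locally finite. It has finite asymptotic Assouad–Nagata dimension by [BCGO, appendix, Theorem 1], which sharpens a theorem of Dymara and Schick. Again Theorem A applies.

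Finally, Lafforgue [La2] proved the Baum–Connes conjecture without coefficients for every group with property RD that acts properly and cocompactly on a proper CAT(0) space; see also [Ch, §1]. ∎
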